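\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\Tan}{\mathrm T}
\newcommand{\diff}{\mathrm d}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\HFl}{\mathrm{HF}^{\mathrm{loc}}}

\begin{document}

\title{The Conley Conjecture for Magnetic Flows on Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, on a closed Riemannian surface of non-positive Euler characteristic, the flow of an arbitrary magnetic field has infinitely many periodic orbits on almost every energy level. For non-exact fields, this was known only at low energies and above the Ma\~n\'e critical value. Along the way we prove a conjecture of Le Roux for smooth maps: an isolated degenerate fixed point of index one of an area-preserving map is accumulated by periodic orbits.
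\end{abstract}

\maketitle

\begin{quote}
\begin{footnotesize}
\tableofcontents
\end{footnotesize}
\end{quote}

\section{Introduction}

The motion of a charge in a static magnetic field is one of the simplest mechanical systems whose behavior changes qualitatively with the energy. Let $(M,g)$ be a closed Riemannian surface, and let $\sigma$ be a 2-form on $M$. The associated magnetic flow is the Hamiltonian flow of the kinetic energy on $\Tan^*M$, with respect to the canonical symplectic form twisted by $\sigma$. Its orbits of energy $k$ project to the curves whose geodesic curvature is the density of $\sigma$ divided by $\sqrt{2k}$. The study of the closed ones was started in the eighties by Novikov \cite{b:No} and Arnold \cite{b:Ar}. It is by now known that almost every energy level contains a periodic orbit, see \cite{b:CMP, b:Me, b:AB2} and, for recent progress at low energies, \cite{b:ABM}. The word ``almost'' is necessary, since the horocycle flow of a hyperbolic surface is a magnetic flow without periodic orbits.

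It is natural to ask whether there are infinitely many periodic orbits. This is a fixed-energy counterpart of the Conley conjecture, which was proved for Hamiltonian diffeomorphisms by Salamon and Zehnder \cite{b:SZ}, Hingston \cite{b:Hi} and Ginzburg \cite{b:Gi}, and for time-periodic Tonelli Lagrangians by Mazzucchelli \cite{b:Maz}, after work of Long \cite{b:Lo}.

On surfaces of positive genus, the answer is known to be affirmative in three situations. Above the Ma\~n\'e critical value $c$, the action has a minimizer in every non-trivial free homotopy class \cite{b:Me}. At low energies, if the field changes sign, Taimanov \cite{b:Ta} found local minimizers of the action. From their iterates, Abbondandolo, Macarini, Mazzucchelli and Paternain \cite{b:AMMP} obtained infinitely many periodic orbits for almost every $k<c$ when $\sigma$ is exact, and Asselle and Benedetti \cite{b:AB1, b:AB3} did the same for non-exact $\sigma$ below the Taimanov critical value $\tau$. Finally, if the field vanishes nowhere, all sufficiently low levels contain infinitely many periodic orbits, see Ginzburg, G\"urel and Macarini \cite{b:GGM}.

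To our knowledge, the question has remained open in the interval $(\tau,c)$. There, in general, no local minimizer is available, and the levels need not be of contact type or carry a surface of section. On the torus, $c$ is infinite for every non-exact field, so that this interval is a whole half-line.

\subsection{Main result}
In this paper we close this gap. All data are assumed to be $C^\infty$, and periodic orbits are counted geometrically, that is, up to time translation and iteration.

\begin{thm}\label{t:main}
Let $(M,g)$ be a closed connected Riemannian surface with $\chi(M)\leq0$, and let $\sigma$ be any 2-form on $M$. Then, for almost every $k>0$, the magnetic flow has infinitely many periodic orbits of energy $k$.
\end{thm}

The new part of this statement is the following. The definition of $\tau$ is recalled in section~\ref{s:settings}. It is zero if $\sigma$ does not change sign.

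\begin{thm}\label{t:precise}
Assume further that $M$ is oriented and that $\int_M\sigma>0$. There exists $k_*\in[0,\infty]$, which is infinite if $M$ is a torus, such that:
\begin{itemize}
\item[(i)] for almost every $k\in(\tau,k_*)$, there are infinitely many contractible periodic orbits of energy $k$;
\item[(ii)] for every $k>\max\{\tau,k_*\}$ and every non-trivial $\alpha\in\pi_1(M)$, there is a periodic orbit of energy $k$ that is freely homotopic to $\alpha$ or to $\alpha^{-1}$.
\end{itemize}
\end{thm}

Our method says nothing about the sphere and the projective plane, nor about the exceptional energies.

The proof requires a local result of independent interest. Le Roux conjectured that an isolated degenerate fixed point of index one of an area-preserving diffeomorphism is accumulated by periodic orbits, see \cite{b:Ya}. For maps of a surface of finite area that are isotopic to the identity, Yan \cite{b:Ya} found periodic orbits that converge to the fixed point as measures. Such orbits may leave a given neighborhood of the point, and so her theorem cannot be applied to a Poincar\'e map. We prove the conjecture for smooth germs.

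\begin{thm}\label{t:local}
Let $f$ be a smooth area and orientation preserving diffeomorphism between neighborhoods of $0\in\R^2$. Assume that $0$ is an isolated fixed point of index one, and that $1$ is an eigenvalue of $\diff f(0)$. Then every neighborhood of $0$ contains an entire periodic orbit of minimal period $n$, for every sufficiently large $n\in\N$.
\end{thm}

The proof of theorem~\ref{t:precise}(i) follows the scheme of \cite{b:Maz}. In that paper, a homology class of top degree is present in every period. If there are finitely many orbits, the growth of the index forces this class to be carried by an orbit of mean index zero, whose local homology persists under iteration, and this leads to a contradiction. Since the given system has no good functional setting, the argument is run on modifications of it, and an a priori estimate keeps the relevant orbits in the unmodified region.

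At fixed energy the period is not at our disposal, and we replace it by the number of turns of the velocity. Above $\tau$, the energy levels enclose a symplectic section of $\Tan^*M$. Over an annular covering of $M$, the complement of this section is an open subset of $\Tan^*\T^2$, and the number of turns becomes a free homotopy class. Below $k_*$, a Lagrangian torus lies outside the energy level, and this makes the top degree spectral invariants finite. The lifted levels are not compact, so we modify them at infinity. The a priori bound on the periods comes from the monotonicity argument of Struwe \cite{b:St}.

The last step of the scheme must be changed. A homological vanishing argument as in \cite{b:Maz}, applied to our Hamiltonians, would only produce orbits on nearby energy levels. Theorem~\ref{t:local} produces them on the given one.

\subsection{Organization of the paper}
Section~\ref{s:prel} fixes the notation and states the results that we quote. In section~\ref{s:annuli} we construct the symplectic section and establish a dichotomy for the annular coverings of $M$. Section~\ref{s:local}, which is independent of the others, contains the proof of theorem~\ref{t:local}. In section~\ref{s:modif} we introduce the modifications and estimate their spectral invariants. In section~\ref{s:proof} we prove theorems~\ref{t:precise} and~\ref{t:main}.

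\section{Preliminaries}\label{s:prel}

Until section~\ref{s:proof}, $M$ is a closed connected oriented surface of positive genus. We write $\T=\R/\Z$. The lift of an object to a covering space is denoted by the same symbol as the object.

\subsection{Magnetic settings}\label{s:settings}
Let $\pi:\Tan^*M\to M$ be the projection and $\lambda$ the Liouville form. We put $\omega=\diff\lambda+\pi^*\sigma$, and define Hamiltonian vector fields by $\omega(X_H,\cdot)=-\diff H$. Off the zero section, the magnetic flow is a reparametrization of the flow of $E(q,\xi):=|\xi|_q$. We label the levels by the \textbf{speed} $r=\sqrt{2k}$, which is the value of $E$. An orbit is called contractible when its projection to $M$ is.

The \textbf{Ma\~n\'e critical value} $c\in[0,\infty]$ is the infimum of $\frac12\|\theta\|_\infty^2$ over the primitives $\theta$ of $\sigma$ on the universal covering of $M$. We denote by $\Per(D)$ the perimeter of a set $D$. When $\int_M\sigma>0$, we let $r_+$ be the smallest number $r\geq0$ such that
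\begin{equation}\label{e:taimanov}
r\Per(\Pi)+\int_\Pi\sigma\geq0
\end{equation}
for all smooth compact subsurfaces $\Pi\subseteq M$. The \textbf{Taimanov critical value} is $\tau:=r_+^2/2$. The following known results are needed only to pass from theorem~\ref{t:precise} to theorem~\ref{t:main}.

\begin{thm}\label{t:known}
$ $
\begin{itemize}
\item[(i)] If $k>c$, every non-trivial free homotopy class contains a periodic orbit of energy $k$ \cite{b:Me}.
\item[(ii)] If $\sigma$ is exact, there are infinitely many periodic orbits of energy $k$ for almost every $k\in(0,c)$ \cite{b:AMMP}.
\item[(iii)] If $\int_M\sigma>0$, the same holds for almost every $k\in(0,\min\{\tau,c\})$ \cite{b:AB1, b:AB3}.
\end{itemize}
\end{thm}

\subsection{Mean index and local Floer homology}
Let $y$ be a 1-periodic Hamiltonian orbit in dimension $2n$, with a symplectic trivialization along it. It has a \textbf{mean index} $\Delta(y)\in\R$, which is continuous under perturbation and homogeneous under iteration. If $y$ is isolated, it also has a \textbf{local Floer homology} $\HFl_*(y)$, which we take with $\Z_2$ coefficients. We will use the following facts, see \cite{b:SZ, b:Gi, b:GG}.
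\begin{itemize}
\item[\textbf{(L1)}] $\HFl_j(y)=0$ if $|j-\Delta(y)|>n$. If $y$ is non-degenerate, the same holds for $|j-\Delta(y)|= n$.
\item[\textbf{(L2)}] The pair $(\Delta(y),\HFl_*(y))$ is determined by the germ of the time-one map, up to a simultaneous shift by an even integer. For a product of germs, the mean indices add up and the K\"unneth formula holds.
\item[\textbf{(L3)}] If the linearized time-one map has spectrum $\{\mu,\mu^{-1}\}$ or $\{1,1,\mu,\mu^{-1}\}$, then $\exp(i\pi\Delta(y))=(\mu/|\mu|)^{\pm1}$.
\item[\textbf{(L4)}] Let $f$ be a planar germ with an isolated fixed point and unipotent linear part, graded so that $\Delta=0$. Then $\HFl_j(f)$ is the local homology in degree $j+1$ of a generating function of $f$. The iterates of $f$ have the same local Floer homology as $f$ and, in particular, the same fixed point index (see also \cite{b:SS}).
\end{itemize}
The local homology of an isolated critical point in the plane lives in degrees $0,1,2$, and its Euler characteristic is the index of the gradient. It is non-zero in degree $0$ or $2$ only at a strict local extremum, where the index is one (see \cite{b:Ch}). Thus the index is one exactly at the extrema, and in \textbf{(L4)} the homology $\HFl_*(f)$ is concentrated in degree $0$ unless the fixed point has index one.

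\subsection{Spectral invariants of $\Tan^*\T^2$}\label{s:spectral}
We use coordinates $(Q,P)\in\T^2\times\R^2$ on $\Tan^*\T^2$, the form $\diff P_1\wedge\diff Q_1+\diff P_2\wedge\diff Q_2$, and the coordinate trivialization. A loop has \textbf{winding} $w$ if its homology class is $(0,-w)$. A Hamiltonian $H:\T\times\Tan^*\T^2\to\R$ is \textbf{admissible} if, outside a compact set, it is a polynomial of degree two in $P$ with positive definite leading part. The action of a loop is $\int(P\,\diff Q-H\,\diff t)$.

Let $w\in\N$. The actions of the 1-periodic orbits of $H$ of winding $w$ form a compact set $\mathrm{Spec}_w(H)$ of measure zero. The Floer homology of these orbits is the homology of a component of the loop space of $\T^2$, that is, $\mathrm H_*(\T^2)$, see \cite{b:AS}. Let $c_w(H)$ be the spectral invariant of the non-zero class of degree $2$. It has the following standard properties.
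\begin{itemize}
\item[\textbf{(S1)}] If $H\leq H'+b$ for some $b\in\R$, then $c_w(H')\leq c_w(H)+b$.
\item[\textbf{(S2)}] $c_w(H)\in\mathrm{Spec}_w(H)$. If all the orbits of winding $w$ and action $c_w(H)$ are isolated, then one of them has $\HFl_2\neq0$.
\end{itemize}
In the spirit of the relative capacities of \cite{b:BPS}, for a compact set $K\subset\Tan^*\T^2$ we put
\[
c_w(K):=\inf\{c_w(H)\,|\,H\text{ admissible},\ H\leq0\text{ on }\T\times K\}.
\]
This number is non-decreasing with respect to inclusion.

\begin{lem}\label{l:bounds}
Let $L=\T^2\times\{(0,a)\}$. If $L\subseteq K\subset\{P_2\geq0\}$, then $-wa\leq c_w(K)\leq0$.
\end{lem}

\begin{proof}
By \textbf{(S2)}, for $C>0$ and $b\in\R$ we have
\[
c_w\big(C|P-(0,b)|^2\big)=-wb+w^2/(4C).
\]
Let $\epsilon>0$. If $H$ is admissible and $H\leq0$ on $L$, then $H\leq\epsilon+C|P-(0,a)|^2$ for large $C$, and so $c_w(H)\geq-wa-\epsilon$. On the other hand, for large $R$, the function
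\[
\tfrac{w}{2R}\big(|P-(0,R-\epsilon)|^2-R^2\big)
\]
is negative on $K$, and its spectral invariant is $w\epsilon$.
\end{proof}

\section{Symplectic sections and annular coverings}\label{s:annuli}

In this section we assume that $\int_M\sigma>0$.

\subsection{Symplectic sections}
The graph of a 1-form $\theta$ is a symplectic surface in $(\Tan^*M,\omega)$ if $\sigma+\diff\theta>0$. A duality argument in the style of Sullivan \cite{b:Su} shows that such graphs exist inside every level above $\tau$.

\begin{lem}\label{l:section}
For every $r>r_+$ there is a smooth 1-form $\theta$ on $M$ such that $\|\theta\|_\infty<r$ and $\sigma+\diff\theta>0$.
\end{lem}

\begin{proof}
Otherwise, the convex set $\{\sigma+\diff\theta\,|\,\|\theta\|_\infty<r\}$ misses the open cone of positive continuous 2-forms. The Hahn--Banach theorem gives a non-zero positive functional $u$ on continuous 2-forms such that $\langle u,\sigma+\diff\theta\rangle\leq0$ whenever $\|\theta\|_\infty<r$. The derivative of $u$ is then a measure, so $u$ is a non-negative function of bounded variation. Taking the supremum over $\theta$ and using the coarea formula, we get
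\[
0\geq r|\diff u|(M)+\int_Mu\,\sigma=\int_0^\infty\Big(r\Per\{u>t\}+\int_{\{u>t\}}\sigma\Big)\diff t.
\]
By approximation, \eqref{e:taimanov} holds with the constant $r_+$ for all sets of finite perimeter. Hence the integrand is positive when $\{u>t\}$ has positive perimeter. It is also positive when this set has full measure. Thus $u=0$, a contradiction.
\end{proof}

An \textbf{annular covering} $A\to M$ is the covering associated with the subgroup generated by a non-trivial $\alpha\in\pi_1(M)$. It is an open annulus with a complete metric of bounded geometry, and so both of its ends have infinite area. We put
\[
r_A:=\sup_\Pi\frac{1}{\Per(\Pi)}\int_\Pi\sigma\in[0,\infty],
\]
where $\Pi$ ranges over the smooth compact essential annuli in $A$. If $M$ is a torus then $r_A=\infty$, as one sees by taking unions of many consecutive fundamental domains. We now treat separately the speeds above and below $r_A$.

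\subsection{Annuli with small flux}
Here we minimize Taimanov's functional \cite{b:Ta, b:CMP} among neighborhoods of one end of $A$.

\begin{prop}\label{p:high}
If $r>\max\{r_+,r_A\}$, then $A$ contains an essential simple closed curve that is the projection of a periodic orbit of speed $r$.
\end{prop}

\begin{proof}
Take $\theta$ from lemma~\ref{l:section}, and put $s:=\max\{\|\theta\|_\infty,r_A\}<r$. By Stokes' theorem, every compact domain $D\subset A$ with piecewise $C^1$ boundary satisfies
\begin{equation}\label{e:lower}
\int_D\sigma\geq-s\Per(D).
\end{equation}
If $D$ is connected and contains an essential loop, then filling its holes produces an essential annulus. Applying \eqref{e:lower} to the holes, we obtain in this case
\begin{equation}\label{e:upper}
\int_D\sigma\leq s\Per(D).
\end{equation}

Identify $A$ with $\T\times\R$, with coordinates $(x,y)$. For $R>2$, let $\Omega$ minimize
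\[
r\Per(\Omega)-\int_{\Omega\cap\{y<R\}}\sigma
\]
among the sets of finite perimeter with $\{y>R\}\subseteq\Omega\subseteq\{y>-R\}$. A minimizer exists by compactness. Since the obstacles are smooth, it is an almost minimizer of the perimeter. We can therefore take it to be open and bounded by finitely many disjoint embedded $C^1$ circles, see \cite{b:Mag}. In $\{|y|<R\}$ these circles are smooth and, suitably oriented, they solve the magnetic equation at speed $r$.

The complement of $\Omega$ has no bounded component, since by \eqref{e:lower} adding one to $\Omega$ would decrease the functional. Hence the complement is connected. Every circle separates $A$, so the component $\Omega'$ of $\Omega$ that contains $\{y>R\}$ is bounded by a single circle $\gamma$, which is essential. It suffices to show that $\gamma$ stays in a compact set independent of $R$.

Choose $t\in(0,1)$ such that $\{y=t\}$ is transverse to $\partial\Omega$. Below, $C$ denotes constants independent of $R$. Let $\ell_1$ be the length of $\partial\Omega\cap\{y>t\}$. Comparing $\Omega$ with $\Omega\cup\{y>t\}$ and using \eqref{e:lower}, we get
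\[
r\ell_1\leq C-\int_{\{y>t\}\setminus\Omega}\sigma\leq C+s\ell_1.
\]
Let $\ell_2$ be the length of $\gamma\cap\{y<t\}$, and put $D=\Omega'\cap\{y<t\}$. We compare $\Omega$ with $\Omega\setminus D$, and apply \eqref{e:upper} to the connected domain $\overline D\cup\{t\leq y\leq2\}$. This gives
\[
r\ell_2\leq C+\int_D\sigma\leq C+s\ell_2.
\]
Thus the length of $\gamma$ is bounded. If $\gamma$ meets $\{y=t\}$ we are done. Otherwise these two circles bound an annulus of bounded perimeter. By \eqref{e:upper} and Stokes' theorem, its $(\sigma+\diff\theta)$-area is bounded. Since both ends of $A$ have infinite area, $\gamma$ cannot escape to infinity.
\end{proof}

\subsection{Annuli with large flux}\label{s:large}
For $r>0$, consider the outer region
\[
O_r:=\{E>r\}\subset\Tan^*A.
\]

\begin{prop}\label{p:embedding}
Let $r_+<r_1<r_2<r_A$. There is a symplectic embedding of $O_{r_1}$ into $\{P_2>0\}\subset\Tan^*\T^2$ which is a homotopy equivalence and sends the suitably oriented fiber circles to loops of winding $1$. Moreover, the image of $O_{r_2}$ contains a torus $L=\T^2\times\{(0,a)\}$.
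\end{prop}

\begin{proof}
Choose $\theta$ with $\|\theta\|_\infty<r_1$ and $\sigma+\diff\theta>0$, and an essential annulus $\Pi\subset A$ with $\int_\Pi\sigma>r_2\Per(\Pi)$. Since the ends of $A$ have infinite area, Moser's argument gives coordinates $(x,y)\in\T\times\R$ on $A$ in which
\[
\sigma+\diff\theta=\diff x\wedge\diff y,\qquad\Pi=\{y_-\leq y\leq y_+\}.
\]
Every orientation preserving diffeomorphism of a horizontal circle extends to a Hamiltonian diffeomorphism supported near the circle. We can therefore arrange that the positive functions
\[
\ell_+:=r_2|\partial_x|-\theta(\partial_x)\ \text{ on }\{y=y_+\},\qquad
\ell_-:=r_2|\partial_x|+\theta(\partial_x)\ \text{ on }\{y=y_-\}
\]
are constant. By Stokes' theorem,
\[
\ell_++\ell_-=r_2\Per(\Pi)+\int_\Pi\diff\theta<\int_\Pi(\sigma+\diff\theta)=y_+-y_-.
\]
After a translation in $y$, we thus have $y_+>\ell_+$ and $y_-<-\ell_-$.

Write covectors as $\xi=\theta+p_x\diff x+p_y\diff y$, and introduce the guiding center coordinates $Q_1=x+p_y$ and $P_1=p_x-y$. Then
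\[
\omega=\diff p_x\wedge\diff x+\diff p_y\wedge\diff y+\diff x\wedge\diff y=\diff P_1\wedge\diff Q_1+\diff p_y\wedge\diff p_x.
\]
If $|\xi|\leq r_2$, then $p_x\leq\ell_+$ over $\{y=y_+\}$ and $p_x\geq-\ell_-$ over $\{y=y_-\}$. Hence the compact set
\[
\{P_1=0\}\cap\{E\leq r_2\}\cap\pi^{-1}(\Pi)
\]
projects into the open strip $\{y_-<p_x<y_+\}$ of the $(p_x,p_y)$-plane. Let $\Gamma$ be an ellipse with horizontal axis $[y_-,y_+]\times\{0\}$, tall enough to surround this projection. The torus
\[
L:=\{P_1=0,\ (p_x,p_y)\in\Gamma\}
\]
lies over $\Pi$, and is therefore contained in $O_{r_2}$.

The ellipse $\Gamma$ surrounds the origin. Let $a$ be the area that it bounds, and let $P_2(p_x,p_y)$ be the positively 2-homogeneous function that equals $a$ on $\Gamma$. There is an angle $Q_2\in\T$ on the punctured plane such that $\diff p_y\wedge\diff p_x=\diff P_2\wedge\diff Q_2$. Then $(Q,P)$ identifies the complement of the graph of $\theta$ with $\{P_2>0\}$, and its restriction to $O_{r_1}$ is the required embedding.
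\end{proof}

From now on we regard $O_{r_1}$ as a subset of $\Tan^*\T^2$. For $r\in[r_1,r_2]$ and $w\in\N$, we define
\begin{equation}\label{e:cw}
c_w(r):=\sup\{c_w(K)\,|\,K\text{ compact},\ L\subseteq K\subset O_r\}.
\end{equation}
This function of $r$ is non-increasing, and it is finite by lemma~\ref{l:bounds}.

\section{Periodic orbits near a degenerate extremum}\label{s:local}

In this section we prove theorem~\ref{t:local}. We extend the germ to the plane, and take the periodic orbits that turn once around the origin. An almost conserved quantity will prevent them from drifting away.

\subsection{Extension of the germ}
Let $J$ be the rotation by $\pi/2$, and fix a small absolute constant $\eta>0$ (the value $10^{-3}$ will do). Since $\diff f(0)$ is unipotent, a linear symplectic conjugation makes it as close to the identity as we wish. Put
\[
v(z):=f(z)-z,\qquad m(z):=\tfrac12(z+f(z)).
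\]
Near the origin, $f$ has a generating function $S$ with $S(0)=0$ and $\|\diff^2S\|\leq\eta/10$, defined by
\begin{equation}\label{e:gen}
v(z)=J\nabla S(m(z)).
\end{equation}
The origin is an isolated zero of $\nabla S$ of index one, hence a strict local extremum. Replacing $f$ by $f^{-1}$ changes the sign of $S$, so we can assume that it is a minimum.

Evaluating the Taylor expansion of $S\geq0$ at $z-10\nabla S(z)/\eta$, we get $|\nabla S|^2\leq\eta S/5$ near the origin. For small $e>0$, the component $B$ of $\{S\leq e\}$ that contains the origin is a closed disc, by the Poincar\'e--Hopf theorem. Extend $S|_B$ to a smooth function $\widehat S$ on $\R^2$ that exceeds $e$ and has no critical points outside $B$, and equals $|z|^2$ near infinity. Choose a function $\chi$ with $0<\chi'\leq1$ and $|\chi''|\leq4/e$, such that $\chi(s)=s$ for $s\leq e/2$ and $\chi'$ is a small constant $\kappa>0$ on $[e,\infty)$. The Hessian of $\chi\circ\widehat S$ is bounded by $\eta/10+4\eta/5$ on $B$, and by a multiple of $\kappa$ outside $B$.

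We can therefore assume that $S$ is defined on $\R^2$, that the origin is its only critical point, that $S=\kappa|z|^2+\mathrm{const}$ near infinity, and that
\begin{equation}\label{e:glaeser}
\|\diff^2S\|\leq\eta,\qquad|\nabla S|^2\leq2\eta S.
\end{equation}
Now \eqref{e:gen} defines an area-preserving diffeomorphism $f$ of $\R^2$ with the given germ. Near infinity it is a rotation by a small positive angle. We fix a closed disc $\mathbb D$, centered at the origin, whose boundary lies in that region.

\subsection{Orbits that turn once}

\begin{lem}\label{l:once}
There is $C_0>0$ such that, for every large $n$, the map $f$ has an orbit $(z_j)_{j\in\Z/n\Z}$ in $\mathbb D$ of minimal period $n$ with $\sum_j|v(z_j)|^2\leq C_0$.
\end{lem}

\begin{proof}
Since $|v|\leq\eta|m|$, for $z\neq0$ the segment $[z,f(z)]$ misses the origin and is seen from it under a small angle. Blow up the origin of $\mathbb D$. Then $f$ becomes an area-preserving homeomorphism of a closed annulus, and this angle defines a lift of it. Its rotation number is positive on the outer boundary. It is zero on the inner boundary, because $\diff f(0)$ has a fixed vector. By the Poincar\'e--Birkhoff theorem (see \cite{b:Fr}), for every large $n$ there is an $n$-periodic orbit $(z_j)$ in $\mathbb D\setminus\{0\}$ such that the closed polygon with vertices $z_j$ has winding number one. In particular $n$ is its minimal period. We write $v_j=v(z_j)$ and $m_j=m(z_j)$.

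Each gradient line of $S$ in $\R^2\setminus\{0\}$ crosses $\partial\mathbb D$ exactly once. This defines a submersion $\vartheta:\R^2\setminus\{0\}\to\T$, homotopic to the polar angle, with $\diff\vartheta(\nabla S)=0$ and $\diff\vartheta(J\nabla S)>0$. On the ball of center $m_j$ and radius $|v_j|$ we have
\begin{equation}\label{e:straight}
|\nabla S-\nabla S(m_j)|\leq\eta|v_j|=\eta|\nabla S(m_j)|.
\end{equation}
Hence $\vartheta$ increases strictly along every edge of the polygon. Its total increment is one, so the parametrized polygon meets each gradient line exactly once.

We claim that the balls of center $m_j$ and radius $|v_j|/10$ are pairwise disjoint. Otherwise, there are $i\neq j$ with $|m_i-m_j|\leq|v_j|/5$. By \eqref{e:straight}, the gradient line through $m_i$ is almost orthogonal to $v_j$ as long as it stays within distance $|v_j|$ from $m_j$. It therefore crosses the interior of the $j$-th edge. It also passes through the midpoint of the $i$-th edge, which is a contradiction. All the balls lie in a fixed bounded set, and the lemma follows by adding their areas.
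\end{proof}

\subsection{An almost conserved quantity}
The function $S\circ m$ changes by $O(|v|^2)$ at each step, which is too much for our purpose. We correct it by approximating $f$ with a flow. This is a variant of the formal embedding of Takens \cite{b:Tak}. Since $f$ may be infinitely tangent to the identity, we measure the errors in powers of $|v(z)|$ rather than of $|z|$.

\begin{lem}\label{l:flow}
Near the origin there is a smooth vector field $X$, with $|X|\leq2|v|$, whose flow satisfies $\phi^1=f+O(|v|^3)$.
\end{lem}

\begin{proof}
We work with smooth germs at the origin, possibly depending on $t\in[0,1]$. Let $\mathfrak a$ be the ideal generated by the two components of $v$. Consider the commuting matrix-valued functions
\[
\Lambda:=\log\diff f,\qquad W:=\Big(\int_0^1e^{t\Lambda}\,\diff t\Big)^{-1}.
\]
They satisfy $W\diff v=W(e^\Lambda-I)=\Lambda$.

Let $X$ be any vector field with $X\equiv Wv$ modulo $\mathfrak a^2$, so that $\diff X\equiv\Lambda$ modulo $\mathfrak a$. Its flow satisfies
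\[
\phi^t-\mathrm{id}=\Big(\int_0^t\diff\phi^s\,\diff s\Big)X\equiv0\mod\mathfrak a.
\]
Hence $(\diff X)\circ\phi^t\equiv\Lambda$, and the linearized equation gives $\diff\phi^t\equiv e^{t\Lambda}$, both modulo $\mathfrak a$. It follows that
\begin{equation}\label{e:second}
\phi^t-\mathrm{id}\equiv\Big(\int_0^te^{s\Lambda}\,\diff s\Big)Wv,\qquad v\circ\phi^t\equiv e^{t\Lambda}v\mod\mathfrak a^2.
\end{equation}
In particular, the flow $\phi_0^t$ of $Wv$ satisfies $f-\phi_0^1=R[v,v]$, for some smooth field $R$ of $\R^2$-valued bilinear maps.

Now take $X=Wv+K[v,v]$, where $K$ is another such field. By \eqref{e:second}, the difference $d_t=\phi^t-\phi_0^t$ is $O(|v|^2)$ and solves
\[
\partial_td_t=\Lambda d_t+K[e^{t\Lambda}v,e^{t\Lambda}v]+O(|v|^3).
\]
Therefore $d_1=\widetilde K[v,v]+O(|v|^3)$, where
\[
\widetilde K=\int_0^1e^{(1-t)\Lambda}K[e^{t\Lambda}\,\cdot\,,e^{t\Lambda}\,\cdot\,]\,\diff t.
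\]
At each point, the linear map $K\mapsto\widetilde K$ is close to the identity. We can thus choose a smooth $K$ with $\widetilde K=R$. Finally, $W$ is close to the identity, and so $|X|\leq2|v|$ near the origin.
\end{proof}

\begin{lem}\label{l:integral}
Near the origin there is a function $I$ such that, for some $C_1>0$,
\[
\tfrac12\,S\circ m\leq I\leq2\,S\circ m,\qquad|I\circ f-I|\leq C_1|v|^2I.
\]
\end{lem}

\begin{proof}
Let $\omega_0=\langle J\,\cdot,\cdot\rangle$ be the area form, and $\lambda_0=\frac12\omega_0(z,\diff z)$. For two paths $a,b:[0,1]\to\R^2$ with the same endpoints, an integration by parts gives
\begin{equation}\label{e:area}
\int_a\lambda_0-\int_b\lambda_0=\frac12\int_0^1\omega_0(a-b,\dot a+\dot b)\,\diff t.
\end{equation}
By \eqref{e:gen}, the function $F(z):=\int_{[z,f(z)]}\lambda_0-S(m(z))$ is a primitive of $f^*\lambda_0-\lambda_0$. We join $z$ to $f(z)$ by the path
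\[
\gamma_z(t):=\phi^t(z)+t\big(f(z)-\phi^1(z)\big),
\]
whose speed is at most $3|v(z)|$ when $z$ is near the origin, and we set
\[
I(z):=\int_{\gamma_z}\lambda_0-F(z).
\]
By \eqref{e:area} and \eqref{e:glaeser}, we have $|I-S\circ m|\leq8|v|^2\leq16\eta\,S\circ m$. This proves the first assertion.

Integrating $\diff F$ along $\gamma_z$, we obtain
\[
I(f(z))-I(z)=\int_{\gamma_{f(z)}}\lambda_0-\int_{f\circ\gamma_z}\lambda_0.
\]
These two paths have the same endpoints and speed $O(|v(z)|)$. By lemma~\ref{l:flow}, each of them equals $\phi^{1+t}(z)+O(|v(z)|^3)$ at time $t$. Hence \eqref{e:area} gives $I\circ f-I=O(|v|^4)$. We conclude by noting that $|v|^2\leq4\eta I$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{t:local}]
The sets $U_b=\{S\circ m\leq b\}$, with $b>0$, form a basis of neighborhoods of the origin. Fix $b$ so small that lemma~\ref{l:integral} holds on $U_b\cup f(U_b)$, and that $f$ agrees there with the original germ. Consider the orbit given by lemma~\ref{l:once}. After a shift of the indices, $|v(z_0)|^2\leq C_0/n$. Since $v$ vanishes only at the origin, for large $n$ we have
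\[
4e^{C_0C_1}S(m(z_0))\leq b.
\]
If $z_0,\dots,z_{j-1}\in U_b$ for some $j\leq n$, then
\[
S(m(z_j))\leq2I(z_j)\leq2I(z_0)\prod_{i<j}\big(1+C_1|v(z_i)|^2\big)\leq4e^{C_0C_1}S(m(z_0))\leq b.
\]
By induction, the whole orbit lies in $U_b$.
\end{proof}

\section{Modifications at infinity}\label{s:modif}

We return to the setting of section~\ref{s:large}. The aim of this section is the following statement about the functions \eqref{e:cw}.

\begin{thm}\label{t:slope}
Let $r\in(r_1,r_2)$, and assume that there are only finitely many contractible periodic orbits of speed $r$. Then, for every sufficiently large prime $w$, the function $c_w$ is not differentiable at $r$.
\end{thm}

Let $Y=E^{-1}(r)\subset\Tan^*M$. We orient its orbits by the Hamiltonian vector field of $r-E$, and denote by $\mathcal X$ the finite set of simple contractible ones. The fiber class generates an infinite cyclic central subgroup of $\pi_1(Y)$, which is the kernel of the projection to $\pi_1(M)$. Thus every loop in $Y$ that is contractible in $M$ is a multiple of the fiber. We call this multiple its winding. It is the winding, in the sense of section~\ref{s:spectral}, of each of its lifts to $O_{r_1}\subset\Tan^*\T^2$.

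\subsection{Tubes}
We first choose a defining function for $Y$ whose levels all look alike near the orbits in $\mathcal X$. Near $x\in\mathcal X$, take a $\T$-valued function $\varphi$ that has positive derivative and degree one along $x$. The vector field $X_\varphi$ is transverse to $Y$, so we can define a function $u$ near $x$ by
\[
u|_Y=0,\qquad\diff u(X_\varphi)=-1.
\]
Then $\diff\varphi(X_u)=1$, the flows of $X_u$ and $X_\varphi$ commute, and $u$ is a positive multiple of $r-E$. By means of a partition of unity, we extend $u$ to the complement of the zero section in such a way that $u=r-E$ away from $Y$ and, for some $C\geq1$,
\begin{equation}\label{e:compare}
C^{-1}\leq\frac{u}{r-E}\leq C.
\end{equation}
We fix small disjoint tubular neighborhoods of the orbits $x\in\mathcal X$ on which $\diff u(X_\varphi)=-1$, and call them \textbf{tubes}. The translates of $x$ under the flow of $X_\varphi$ are 1-periodic orbits of $u$. They fill a cylinder, the \textbf{core} of the tube.

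Near a point of the core, the joint level of $u$ and $\varphi$ is a symplectic disc. Spreading a Darboux coordinate $z$ of this disc by the two flows, we obtain Darboux coordinates $(u,\varphi,z)$. The time-one map of $u$ commutes with both flows, and so it has the form
\begin{equation}\label{e:product}
(u,\varphi,z)\mapsto(u,\varphi,f_x(z)),
\end{equation}
where $f_x$ is conjugate to the Poincar\'e map of $x$. A periodic orbit of $f_x$ near the origin gives a contractible periodic orbit in $Y$. Since $\mathcal X$ is finite, some neighborhood of the origin contains no periodic orbit of $f_x$ other than the origin itself.

\subsection{Local homology under iteration}
Let $x\in\mathcal X$ have winding $1$. We denote by $\delta(x)$ the mean index of a lift of $x$ to $O_{r_1}$, seen as a 1-periodic orbit of $u$, in the trivialization of $\Tan^*\T^2$. This number does not depend on the lift. Indeed, the mean index relative to the vertical distribution of $\Tan^*A$ can be computed in $\Tan^*M$, and the difference between the two indices depends only on the homotopy class of the lift in $O_{r_1}$.

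\begin{lem}\label{l:iteration}
Let $w$ be a sufficiently large prime. Then every periodic orbit in $Y$ of winding $w$ is the $w$-th iterate of some $x\in\mathcal X$ of winding $1$. For each such $x$, one of the following holds:
\begin{itemize}
\item[(a)] $w|\delta(x)|>4$;
\item[(b)] $\delta(x)=0$, and $\HFl_*(f_x^w)$, graded with zero mean index, is concentrated in degree $0$.
\end{itemize}
\end{lem}

\begin{proof}
Since $\pi_1(M)$ is torsion free, the simple orbit underlying a contractible orbit belongs to $\mathcal X$. Its winding divides $w$, and is therefore $1$ if the prime $w$ is large. If $\delta(x)\neq0$, then (a) holds for large $w$.

If $\delta(x)=0$, the eigenvalues of $\diff f_x(0)$ are positive by \textbf{(L3)}. If they differ from $1$, then (b) follows from \textbf{(L1)}. If they are equal to $1$, theorem~\ref{t:local} shows that the fixed point index of $f_x$ is not one. By \textbf{(L4)} the same is true for $f_x^w$, and (b) follows.
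\end{proof}

We fix such a prime $w$ for the rest of the section.

\subsection{The a priori estimate}
Each tube is contractible in $M$. Its preimage in $\Tan^*A$ is thus a locally finite family of disjoint copies of it, with uniformly bounded diameters. We call these copies tubes as well. There is a smooth proper function $\psi:\{E\geq r_1\}\subset\Tan^*A\to[0,\infty)$ such that:
\begin{itemize}
\item $\psi$ is constant on each tube;
\item $\diff E(X_\psi)$ and the projection of $X_\psi$ to the unit cotangent bundle are bounded.
\end{itemize}
To build it, start from a proper non-negative function on $A$ with bounded gradient. Interpolate it to a constant near each tube, by means of a cutoff function lifted from $\Tan^*M$. Then add a function of $E$ that vanishes on the tubes and grows linearly at infinity.

For $\rho>0$, let $\nu:\R\to\R$ be a smooth convex function with $\nu(s)=0$ for $s\leq-\rho$ and $\nu(s)=s$ for $s\geq\rho$. For $\epsilon>0$, we put $b:=\epsilon\psi-3\rho$ and define the \textbf{modification}
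\[
G=G_{\rho,\epsilon}:=b+\nu(u-b).
\]
It satisfies
\begin{gather}
\label{e:max}\max\{u,b\}\leq G\leq\max\{u,b\}+\rho,\\
\label{e:field}X_G=\nu'X_u+(1-\nu')\,\epsilon X_\psi,\qquad0\leq\nu'\leq1.
\end{gather}
On each tube, $G$ is a non-decreasing function of $u$. By \eqref{e:compare} and \eqref{e:max}, for small $\rho$ we have the following.
\begin{itemize}
\item[\textbf{(M1)}] $\{G\leq2\rho\}$ is a compact subset of $O_{r-3C\rho}$.
\item[\textbf{(M2)}] Any given compact subset of $O_{r+2C\rho}$ lies in $\{G\leq-\rho\}$ if $\epsilon$ is small enough.
\end{itemize}

\begin{lem}\label{l:apriori}
For each $T>0$ there is $\rho_0(T)>0$ such that, if $\rho,\epsilon\leq\rho_0(T)$, the following holds. Every periodic orbit of $G$ in $\{|G|\leq\rho\}$, of winding $w$ and period at most $T$, lies in the core of a tube around an orbit of winding $1$, and runs $w$ times around it.
\end{lem}

\begin{proof}
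Consider a sequence $y_n$ of such orbits with $\rho_n,\epsilon_n\to0$. Suppose that $\nu'$ vanishes identically along $y_n$. By \eqref{e:field}, the projection of $y_n$ to the unit cotangent bundle then has length $O(\epsilon_n)$. For large $n$ this is impossible, since the projection is not contractible.

Hence $u>b-\rho_n$ at some point of $y_n$. At this point, \eqref{e:max} gives $-3\rho_n\leq u\leq\rho_n$. By \eqref{e:field}, the derivative of $u$ along $y_n$ is $O(\epsilon_n)$, and so $u\circ y_n\to0$ uniformly. Project the curves $y_n$ to $\Tan^*M$. By \eqref{e:field}, a subsequence converges uniformly to a monotone reparametrization of a periodic orbit in $Y$ of winding $w$. By lemma~\ref{l:iteration}, this is the $w$-th iterate of some $x\in\mathcal X$.

For large $n$ in the subsequence, $y_n$ thus lies in a tube, where it is a reparametrized orbit of $u$. It corresponds to a periodic orbit of $f_x$ arbitrarily close to the origin, and so it lies in the core.
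\end{proof}

\subsection{Modifications and spectral invariants}

\begin{prop}\label{p:gap}
Let $\rho,\epsilon\leq\rho_0(T)$ be such that $\{G\leq2\rho\}\subset O_{r_1}$ and $L\subset\{G\leq-\rho\}$. Then
\[
c_w(\{G\leq2\rho\})\geq c_w(\{G\leq-\rho\})+T\rho.
\]
\end{prop}

\begin{proof}
Let $H$ be admissible and non-positive on $\{G\leq2\rho\}$. Choose an autonomous admissible Hamiltonian $H_0\geq H$ that vanishes on a neighborhood $V$ of $\{G\leq\rho\}$. Let $\beta:\R\to\R$ be a smooth function with $0\leq\beta'\leq T$, equal to $-T\rho$ on $(-\infty,-\rho]$ and to $0$ on $[\rho,\infty)$. We extend $\beta\circ G$ by zero to $\Tan^*\T^2$, and put
\[
H_s:=H_0+s\,\beta\circ G,\qquad s\in[0,1].
\]
We claim that
\begin{equation}\label{e:claim}
c_w(H_s)\in\mathrm{Spec}_w(H_0),\qquad\forall s\in[0,1].
\end{equation}
Assume this for a moment. The function $s\mapsto c_w(H_s)$ is continuous and takes values in a null set, so it is constant. Since $H_1+T\rho$ vanishes on $\{G\leq-\rho\}$, property \textbf{(S1)} gives
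\[
c_w(\{G\leq-\rho\})\leq c_w(H_1)-T\rho=c_w(H_0)-T\rho\leq c_w(H)-T\rho.
\]
The proposition follows by taking the infimum over $H$.

Let us prove \eqref{e:claim}. The orbits of $H_s$ outside $V$ are orbits of $H_0$. By \textbf{(S1)} and \textbf{(S2)}, it is therefore enough to find arbitrarily small perturbations of $H_s$, supported in $V$, all of whose 1-periodic orbits of winding $w$ in $V$ are isolated and have $\HFl_2=0$.

The 1-periodic orbits of $H_s$ of winding $w$ in $V$ are reparametrized orbits of $G$ of period at most $T$ in $\{|G|\leq\rho\}$. By lemma~\ref{l:apriori}, they fill a compact subset $Z$ of the cores of finitely many tubes. In each of these tubes, $H_s$ is a function of $u$. We multiply the perturbations below by a fixed cutoff function that equals $1$ near $Z$. If they are small, the perturbed orbits stay in the region where the cutoff is $1$.

First, we add a small generic multiple of $u$. Near $Z$ the Hamiltonian becomes a function $\kappa(u)$, depending on the tube, such that $w$ is a regular value of $\kappa'$. The orbits now fill finitely many circles $\{u=u_0\}$ of the cores, with $\kappa'(u_0)=w$. Their mean index is $w\delta(x)$. Indeed, we can deform $\kappa$ linearly to the function $wu$ without changing the orbits or the spectrum of their linearization, and by \textbf{(L3)} the mean index stays constant.

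Second, we add $\epsilon'\cos(2\pi(\varphi-wt))$, with $\epsilon'>0$ much smaller. The variables $u$ and $\zeta=\varphi-wt$ then follow the pendulum with Hamiltonian
\[
\kappa(u)-wu+\epsilon'\cos(2\pi\zeta).
\]
Near $\{u=u_0\}$, in the variables $((u-u_0)/\sqrt{\epsilon'},\zeta)$, its vector field has Lipschitz constant $O(\sqrt{\epsilon'})$. Hence its only contractible 1-periodic orbits there are the two equilibria. They are non-degenerate and have mean index close to $0$. By \textbf{(L1)}, their local homology lies in degrees $-1,0,1$.

The perturbed vector field is a combination of the commuting fields $X_u$ and $X_\varphi$, with coefficients that depend only on $(t,u,\varphi)$. By \eqref{e:product}, each circle is thus replaced by two isolated orbits $y$, at which the time-one map is the product of the time-one map of the pendulum with $f_x^w$. Moreover, $\Delta(y)\to w\delta(x)$ as $\epsilon'\to0$.

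In case (a) of lemma~\ref{l:iteration}, we have $|\Delta(y)|>4$, and $\HFl_2(y)=0$ by \textbf{(L1)}. In case (b), the mean indices of $y$ and of both factors are close to zero, so there is no shift in \textbf{(L2)}. By the K\"unneth formula, $\HFl_*(y)$ lies in degrees $-1,0,1$. This proves \eqref{e:claim}.
\end{proof}

\begin{proof}[Proof of theorem~\ref{t:slope}]
Fix $T>0$, and let $\rho\leq\rho_0(T)$ be small. Let $K$ be a compact set with $L\subseteq K\subset O_{r+2C\rho}$. For small $\epsilon$, properties \textbf{(M1)}, \textbf{(M2)} and proposition~\ref{p:gap} give
\[
c_w(r-3C\rho)\geq c_w(\{G\leq2\rho\})\geq c_w(K)+T\rho.
\]
Taking the supremum over $K$, we obtain
\[
c_w(r-3C\rho)-c_w(r+2C\rho)\geq T\rho.
\]
If $c_w$ were differentiable at $r$, letting $\rho\to0$ would give $5C|c_w'(r)|\geq T$. This is impossible, since $T$ is arbitrary and neither $C$ nor $w$ depends on it.
\end{proof}

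\section{Proof of theorems~\ref{t:precise} and~\ref{t:main}}\label{s:proof}

We begin with theorem~\ref{t:precise}. Let $r_*$ be the supremum of $r_A$ over all annular coverings $A$, and put $k_*:=r_*^2/2$. We have already seen that $k_*=\infty$ on the torus. Part (ii) is proposition~\ref{p:high}.

For part (i), we cover $(r_+,r_*)$ by countably many intervals $(r_1,r_2)$ such that $r_+<r_1<r_2<r_A$ for some $A$. On each of them, the functions $c_w$, for $w\in\N$, are finite and monotone. By Lebesgue's theorem, at almost every $r$ they are all differentiable. By theorem~\ref{t:slope}, for every such $r$ there are infinitely many contractible periodic orbits of speed $r$. This proves theorem~\ref{t:precise}.

We now turn to theorem~\ref{t:main}. A periodic orbit has finitely many lifts to a finite covering. By passing to the orientation covering, we can therefore assume that $M$ is orientable and has positive genus. We orient it so that $\int_M\sigma\geq0$.

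There are infinitely many pairwise non-proportional classes in $\mathrm H_1(M;\Z)$, and periodic orbits in such classes are geometrically distinct. By theorem~\ref{t:known}(i), the conclusion thus holds for every $k>c$. If $\sigma$ is exact, theorem~\ref{t:known}(ii) covers almost every $k<c$.

Assume now that $\int_M\sigma>0$. By parts (i) and (iii) of theorem~\ref{t:known}, the conclusion holds for almost every $k<\tau$. By theorem~\ref{t:precise}, it holds for almost every $k\in(\tau,k_*)$ and for every $k>\max\{\tau,k_*\}$. These ranges exhaust $(0,\infty)$ up to a null set. \qed

\begin{thebibliography}{AMMP}
\footnotesize

\bibitem[AMMP]{b:AMMP} \textsc{A. Abbondandolo, L. Macarini, M. Mazzucchelli, G.P. Paternain}, \emph{Infinitely many periodic orbits of exact magnetic flows on surfaces for almost every subcritical energy level}, J. Eur. Math. Soc. \textbf{19} (2017), 551--579.

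\bibitem[AS]{b:AS} \textsc{A. Abbondandolo, M. Schwarz}, \emph{On the Floer homology of cotangent bundles}, Comm. Pure Appl. Math. \textbf{59} (2006), 254--316.

\bibitem[Ar]{b:Ar} \textsc{V.I. Arnold}, \emph{First steps in symplectic topology}, Russian Math. Surveys \textbf{41} (1986), no.~6, 1--21.

\bibitem[AB1]{b:AB1} \textsc{L. Asselle, G. Benedetti}, \emph{Infinitely many periodic orbits in non-exact oscillating magnetic fields on surfaces with genus at least two for almost every low energy level}, Calc. Var. Partial Differential Equations \textbf{54} (2015), 1525--1545.

\bibitem[AB2]{b:AB2} \textsc{L. Asselle, G. Benedetti}, \emph{The Lusternik--Fet theorem for autonomous Tonelli Hamiltonian systems on twisted cotangent bundles}, J. Topol. Anal. \textbf{8} (2016), 545--570.

\bibitem[AB3]{b:AB3} \textsc{L. Asselle, G. Benedetti}, \emph{On the periodic motions of a charged particle in an oscillating magnetic field on the two-torus}, Math. Z. \textbf{286} (2017), 843--859.

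\bibitem[ABM]{b:ABM} \textsc{V. Assenza, G. Benedetti, L. Macarini}, \emph{Periodic magnetic geodesics with every low energy: existence and localization}, preprint (2026), arXiv:2609.21931.

\bibitem[BPS]{b:BPS} \textsc{P. Biran, L. Polterovich, D. Salamon}, \emph{Propagation in Hamiltonian dynamics and relative symplectic homology}, Duke Math. J. \textbf{119} (2003), 65--118.

\bibitem[Ch]{b:Ch} \textsc{K.-C. Chang}, \textbf{Infinite Dimensional Morse Theory and Multiple Solution Problems}, Birkh\"auser, 1993.

\bibitem[CMP]{b:CMP} \textsc{G. Contreras, L. Macarini, G.P. Paternain}, \emph{Periodic orbits for exact magnetic flows on surfaces}, Int. Math. Res. Not. (2004), no.~8, 361--387.

\bibitem[Fr]{b:Fr} \textsc{J. Franks}, \emph{Generalizations of the Poincar\'e--Birkhoff theorem}, Ann. of Math. \textbf{128} (1988), 139--151.

\bibitem[Gi]{b:Gi} \textsc{V.L. Ginzburg}, \emph{The Conley conjecture}, Ann. of Math. \textbf{172} (2010), 1127--1180.

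\bibitem[GG]{b:GG} \textsc{V.L. Ginzburg, B.Z. G\"urel}, \emph{Local Floer homology and the action gap}, J. Symplectic Geom. \textbf{8} (2010), 323--357.

\bibitem[GGM]{b:GGM} \textsc{V.L. Ginzburg, B.Z. G\"urel, L. Macarini}, \emph{On the Conley conjecture for Reeb flows}, Internat. J. Math. \textbf{26} (2015), 1550047.

\bibitem[Hi]{b:Hi} \textsc{N. Hingston}, \emph{Subharmonic solutions of Hamiltonian equations on tori}, Ann. of Math. \textbf{170} (2009), 529--560.

\bibitem[Lo]{b:Lo} \textsc{Y. Long}, \emph{Multiple periodic points of the Poincar\'e map of Lagrangian systems on tori}, Math. Z. \textbf{233} (2000), 443--470.

\bibitem[Mag]{b:Mag} \textsc{F. Maggi}, \textbf{Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge University Press, 2012.

\bibitem[Maz]{b:Maz} \textsc{M. Mazzucchelli}, \emph{The Lagrangian Conley conjecture}, Comment. Math. Helv. \textbf{86} (2011), 189--246.

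\bibitem[Me]{b:Me} \textsc{W.J. Merry}, \emph{Closed orbits of a charge in a weakly exact magnetic field}, Pacific J. Math. \textbf{247} (2010), 189--212.

\bibitem[No]{b:No} \textsc{S.P. Novikov}, \emph{The Hamiltonian formalism and a many-valued analogue of Morse theory}, Russian Math. Surveys \textbf{37} (1982), no.~5, 1--56.

\bibitem[SZ]{b:SZ} \textsc{D. Salamon, E. Zehnder}, \emph{Morse theory for periodic solutions of Hamiltonian systems and the Maslov index}, Comm. Pure Appl. Math. \textbf{45} (1992), 1303--1360.

\bibitem[SS]{b:SS} \textsc{M. Shub, D. Sullivan}, \emph{A remark on the Lefschetz fixed point formula for differentiable maps}, Topology \textbf{13} (1974), 189--191.

\bibitem[St]{b:St} \textsc{M. Struwe}, \emph{Existence of periodic solutions of Hamiltonian systems on almost every energy surface}, Bol. Soc. Brasil. Mat. \textbf{20} (1990), 49--58.

\bibitem[Su]{b:Su} \textsc{D. Sullivan}, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. \textbf{36} (1976), 225--255.

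\bibitem[Tai]{b:Ta} \textsc{I.A. Taimanov}, \emph{Closed extremals on two-dimensional manifolds}, Russian Math. Surveys \textbf{47} (1992), no.~2, 163--211.

\bibitem[Tak]{b:Tak} \textsc{F. Takens}, \emph{Forced oscillations and bifurcations}, Comm. Math. Inst. Rijksuniv. Utrecht \textbf{3} (1974), 1--59.

\bibitem[Ya]{b:Ya} \textsc{J. Yan}, \emph{Existence of periodic points near an isolated fixed point with Lefschetz index one and zero rotation for area preserving surface homeomorphisms}, Ergodic Theory Dynam. Systems \textbf{36} (2016), 2293--2333.

\end{thebibliography}
\end{document}
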